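# Entire functions with any number of completely invariant Fatou components

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\in\{2,3,\dots,\infty\}$ we construct a transcendental entire function whose Fatou set consists of exactly $n$ completely invariant attracting basins. This settles Baker's problem on completely invariant domains. It also disproves the conjecture that a meromorphic function has at most two completely invariant Fatou components.

## 1. Introduction

A component $U$ of the Fatou set of $f$ is *completely invariant* if $f^{-1}(U)=U$. A rational map has at most two such components. In 1970 Baker [Ba] published a proof that a transcendental entire function has at most one. Duval found a gap in that proof in 2016, and the question has been open since; see [E], [RS], [MRW].

The best previous results are the following.

- Rempe-Gillen and Sixsmith [RS] showed that Baker's topological argument cannot be repaired. The map $e^z+z$ has infinitely many disjoint simply connected domains with connected preimages. These domains are not Fatou components.
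- They also proved Baker's statement under extra hypotheses [RS, Theorem 1.3 and Corollary 1.4]. For example, it holds if $f$ has finitely many singular values, or if $\infty$ is accessible from one of the components.
- For meromorphic functions, the conjectured bound is two [BKL, p. 608], [Be, Question 6]. It is known when there are finitely many singular values [BKL].
- Martí-Pete, Rempe and Waterman [MRW], building on Boc Thaler [BT], constructed *wandering* domains that form Lakes of Wada. They left open whether invariant components can do so. They also asked whether, for an invariant Fatou component $U$, every component of $\mathbb C\setminus\overline U$ must meet the Julia set.

**Theorem 1.** *For every $n\in\{2,3,\dots\}\cup\{\infty\}$ there is a transcendental entire function whose Fatou set has exactly $n$ components. Each of them is completely invariant and is the basin of an attracting fixed point.*

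The boundary of a completely invariant component is the whole Julia set. Together with the accessibility result of [RS], this gives:

**Corollary 2.** *Baker's statement and the conjecture for meromorphic functions are both false. The Julia set of an entire function can be the common boundary of any number of invariant Fatou components, and the last question of [MRW] above has a negative answer. An entire function can have an unbounded invariant Fatou component from which $\infty$ is not accessible.*

**Method.** We start from the key idea of [BT], which has its roots in [EL]. Once an orbit leaves the region where the function has been fixed, an arbitrarily small perturbation sends it into an attracting basin of our choice. Finitely many earlier orbits are kept exactly, and compact pieces of the basins persist.

Boc Thaler uses this to cut off a Fatou component by a sequence of points. We use it to join components of a basin by arcs. As in [RS], these arcs must wind around critical values. There are two difficulties.

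1. Each basin must keep an exit to the region where we are still free, and the arcs have to cross the exits of other basins. In Section 4 we move the exits out of the way, by induction on the escape time.
2. Joining two components might link different basins by a continuum with bounded orbit, which would prevent further joins. In Section 5 we avoid this by inserting new critical points beforehand.

## 2. Models

Throughout, $\Delta$ is an open round disc centred at $0$. A *disc* without qualification is a closed Jordan disc.

### 2.1. Maps with logarithmic ends

For $\alpha\in\Delta$ let $L_\alpha=\{u:\alpha+e^u\in\overline\Delta\}$, with the projection $u\mapsto\alpha+e^u$. A *surface over $\Delta$* is a simply connected bordered Riemann surface $\Sigma$ with a holomorphic map $\pi:\Sigma\to\overline\Delta$ such that:

- $\pi^{-1}(\partial\Delta)=\partial\Sigma$;
- $\Sigma$ has finitely many ends, each isomorphic over $\Delta$ to the end of some $L_\alpha$.

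We call $\alpha$ the asymptotic value of the end. A set *contains the end* if it contains a half-plane $\{\operatorname{Re}u<-M\}$.

Identify the interior of $\Sigma$ conformally with a Jordan domain $\Omega\Subset\Delta$. Then $\pi$ becomes a *map* $F:\Omega\to\Delta$, and the ends become points of $\partial\Omega$. Let $S(F)$ be the finite set of critical and asymptotic values. Covering theory and the maximum principle give the following facts.

**(F1)** $F$ is a covering over $\Delta\setminus S(F)$. Hence isotopies that start at the identity and fix $S(F)$ can be lifted.

**(F2)** If $T$ is a disc or a simply connected domain, the components of $F^{-1}(T)$ are simply connected. Let $T\subset T'$ be two such sets. A component of $F^{-1}(T')$ whose critical points and ends all lie over $\operatorname{int}T$ contains exactly one component of $F^{-1}(T)$.

**(F3)** Suppose $F$ has $n\ge1$ ends and $T$ is a disc with $S(F)\subset\operatorname{int}T$. Then $F^{-1}(\Delta\setminus T)$ has $n$ components, all simply connected, one along each arc of $\partial\Omega$ between ends.

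**(F4)** Let $A$ be a disc whose interior contains the asymptotic value of an end $p$. Let $r$ be an arc from $\partial A$ to $\partial\Delta$ outside $A$. Then lifts of $r$ accumulate at $p$ from both sides, and they start on the component of $F^{-1}(A)$ containing $p$. We call them *far lifts*.

### 2.2. Dynamics

Put $X_j=F^{-j}(\Delta)$, so that $X_0=\Delta$ and $X_1=\Omega$. A point $x\in X_j$ has *level $j$* if $F^j(x)\notin\overline\Omega$. If $S(F)\subset X_j$, then $X_0,\dots,X_{j+1}$ are simply connected domains, by (F2).

A *model* is a map with $n$ ends $p_1,\dots,p_n$ and $n$ distinct attracting fixed points $a_1,\dots,a_n$ such that:

- the immediate basin $U_c$ of $a_c$ contains the end $p_c$;
- every critical point either lies in some $U_c$, or has a critical value that has a level.

Critical points and values of the second kind are called *loose*. Each $U_c$ is simply connected.

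A *core* is a disc $A_c\subset U_c$ whose interior contains $a_c$ and $S(F)\cap U_c$. By (F2), the set $V_c=F^{-1}(A_c)\cap U_c$ is connected. It contains $a_c$, the end $p_c$, and all critical points in $U_c$.

### 2.3. Frames

A *marked set* $P$ is a finite set consisting of the $a_c$ and of points that have a level, including all loose critical values.

A *frame* $R$ consists of discs $A_c$ and arcs $r_c$ from $\partial A_c$ to $\partial\Delta$, called *sticks*. We require that:

- the sets $A_c\cup r_c$ are pairwise disjoint, and $r_c$ meets $A_c$ only at its initial point;
- $A_c\cup r_c$ meets $P$ only in $a_c\in\operatorname{int}A_c$;
- $S(F)\subset P\cup\bigcup_c\operatorname{int}A_c$.

The frame is *true* if each $A_c$ is a core and each $r_c$ runs inside $U_c$ to $p_c$, as an asymptotic curve of $F$, and then continues outside $\overline\Omega$.

The *class* $[r_c]$ is the homotopy class of the path from $a_c$ through $A_c$ and along $r_c$. Homotopies avoid $P\setminus\{a_c\}$, and the endpoint may slide on $\partial\Delta$. If $\tilde r$ is a lift of $r_c$ starting on $V_c$, then $[\tilde r]$ is the class of the path that goes from $a_c$ through $V_c$, along $\tilde r$, and then outside $\overline\Omega$ to $\partial\Delta$. When $P\subset\Omega$, neither $[\tilde r]$ nor the classes of true sticks depend on the choices made.

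Suppose $P\cup S(F)\subset X_j$ and $R$ is true. A disc $T\subset X_{j+1}$ is *adapted at level $j$* if its interior contains the cores and $P\cap X_{j+1}$, and it meets each stick in an initial subarc. The sticks are properly embedded rays in $X_{j+1}$. So adapted discs exist and can be chosen to contain any given compact subset of $X_{j+1}$. They are all isotopic rel $P$.

We use standard surface topology: homotopic systems of disjoint simple arcs are isotopic, the bigon criterion, and point-pushing [FM, Chapters 1, 2 and 4]. Each disc $A_c$ can be treated as a puncture. In particular:

**(T1)** Two frames with the same discs and the same classes of sticks are isotopic rel $P\cup S(F)$.

**(T2)** Suppose two discs contain the discs of a frame in their interiors, meet its sticks in initial subarcs, and are isotopic rel $P$. Then they are related by an isotopy rel $P\cup S(F)$ that preserves the frame.

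**(T3)** Let $X$ be a simply connected domain. If each edge of a tree with vertex set $P\cap X$ is isotopic rel $P$ into $X$, then so is the tree.

### 2.4. Clean models

Let $T$ be a disc, and let $v\notin T$ be a critical value with just one critical point over it, which is simple. A *tether* is an arc from $v$ to $\partial T$ that otherwise avoids $T\cup S(F)$. Its two lifts from the critical point form its *bridge*. The endpoints on $\partial T$ and on $F^{-1}(\partial T)$ are called *feet*.

Given disjoint tethers, form the graph whose vertices are the components of $F^{-1}(T)$ and whose edges are the bridges. By (F2) this graph has no cycles. It is connected if every singular value outside $T$ is tethered.

A model is *clean of depth $m$* if:

- it has exactly $n-1$ loose critical points, all simple;
- their critical values $v_i$ have level $m$, and the points $F^m(v_i)$ are distinct;
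- $a_1,\dots,a_n$ lie in different components of $X_{m+2}$.

Assume the first two conditions, and let $T\subset X_{m+1}$ be a disc containing the cores. Then $F^{-1}(T)$ has exactly $n$ components. Since the graph is a tree, the third condition is equivalent to:

**(C)** There are disjoint tethers whose bridges join the components of $F^{-1}(T)$ containing the $a_c$ according to some tree on $\{1,\dots,n\}$.

Condition (C) is witnessed by finitely many compact paths. It is unaffected by an isotopy of $T$ rel $S(F)\cup\{a_1,\dots,a_n\}$.

## 3. Three surgeries

We say that $F':\Omega'\to\Delta$ is an *arbitrarily small perturbation* of $F$ if it can be chosen as follows for any compact $K\subset\Omega$, any $\varepsilon>0$ and any finite $E\subset\Delta\setminus\partial\Omega$:

- $K\subset\Omega'$ and $|F'-F|<\varepsilon$ on $K$;
- $F'=F$ on $E\cap\Omega$;
- $E\setminus\Omega$ stays outside $\overline{\Omega'}$, except for points that we deliberately capture.

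We always let $E$ contain the orbits of all marked points. So marked points keep their levels, unless their orbits are captured. Given compact subsets of $U_c$ and $X_j$ remain in the corresponding sets $U_c'$ and $X_j'$ for $F'$.

**Lemma 3.** *Let $N_k$ be closed neighbourhoods shrinking to a finite set $Z\subset\partial\mathbb D$. Let $\psi_k:\mathbb D\setminus N_k\to\mathbb D$ be univalent, with $\psi_k(0)=0$, $\psi_k'(0)>0$ and $|\psi_k|=1$ on $\partial\mathbb D\setminus N_k$. Then $\psi_k\to\mathrm{id}$ locally uniformly on $\overline{\mathbb D}\setminus Z$.*

*Proof.* By reflection, the $\psi_k$ extend univalently to domains exhausting $\widehat{\mathbb C}\setminus Z$. They fix $0$ and $\infty$ and send a given point of the circle into the circle. So they form a normal family with univalent limits. Such a limit is a Möbius map, and the normalisation makes it the identity. ∎

**Graft.** Let $s$ be a short arc from a point $y$ to $\partial\Delta$. Cut $\Sigma$ along a lift of $s$. Cut a copy of $L_\alpha$, or of $\overline\Delta$, along a lift of $s$. Glue the two crosswise. This creates one simple critical point over $y$ and, in the case of $L_\alpha$, one new end. Uniformise the result on $\Omega$.

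**Cap.** In an end with asymptotic value $\alpha$, take two lifts of an arc from $\alpha$ to $\partial\Delta$, far out on opposite sides. Discard what lies beyond them, glue them together, and add a point over $\alpha$. This replaces the end by a critical point over $\alpha$. Uniformise on $\Omega$.

**Finger.** This is a version of the exposing of boundary points in [FW]. Let $\gamma$ be an arc from an end $p$ to a point $y$, lying outside $\overline\Omega$ except at $p$. Attach to $\Omega$ a tube of width $t$ around $\gamma$. This gives Jordan domains $\Omega_t\ni y$ depending continuously on $t$. The tube may also end in a fixed round disc about $y$.

Apply Lemma 3 to the inverses of the normalised conformal maps $\psi_t:\Omega\to\Omega_t$. As $t\to0$, we get $\psi_t\to\mathrm{id}$ away from $p$, and $\psi_t^{-1}(y)\to p$.

Now let $\zeta_k\to p$ be any sequence in $\Omega$. Working in the disc coordinate of $\Omega$, choose $t_k\to0$ with $|\psi_{t_k}^{-1}(y)|=|\zeta_k|$. After a small rotation we obtain $\psi$ with $\psi(\zeta_k)=y$. The new map is $F\circ\psi^{-1}$. Alternatively, a small rotation makes $\psi(p)$ the tip of the tube.

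In all three cases $F'\circ\psi=F$, where $\psi$ is a conformal embedding of $\Omega$ minus the slit or the discarded pieces. By Lemma 3, $\psi$ is as close to the identity as we wish away from one boundary point. Composing $\psi$ with an interpolating polynomial close to the identity, we make it fix $E\cap\Omega$, keeping $\psi(\zeta_k)=y$ in the case of a finger. So all three surgeries are arbitrarily small perturbations.

**Capture at level 0.** Let $y\notin\overline\Omega$ lie on a true stick $r_c$. Make a finger along $r_c$ to $y$, with $\zeta_k\in r_c$. The connected set $\psi(A_c\cup(r_c\cap\Omega))$ contains $a_c$ and $y$, and $F'$ maps it into a fixed compact subset of $U_c$. Hence:

**(L)** The point $y$ lies in $U_c'$. It is joined to $A_c$ by a path in $U_c'$ lying arbitrarily close to the part of $r_c$ before $y$.

## 4. Moving the sticks

In this section $n\ge2$. A *$P$-equivalence on $K$* from $F$ to $F'$ is a pair of homeomorphisms $(\theta,\tilde\theta)$ of $\overline\Delta$ such that

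$$F'\circ\tilde\theta=\theta\circ F\quad\text{on }K,$$

where $\theta$ is isotopic to the identity rel $P$, and $\tilde\theta$ is isotopic to the identity rel $K\cap F^{-1}(P)$. We always take $K\supset P\cap\Omega$.

Equivalences can be composed. By (F1), an isotopy rel $P\cup S(F)$ gives an equivalence from $F$ to itself on any $K$.

A frame $R$ is *attainable* if for every compact $K\subset\Omega$ there are:

- an arbitrarily small perturbation $F'$ that is a model with the same loose critical points and values;
- a $P$-equivalence on $K$ such that $\theta(R)$ is a true frame of $F'$.

Attainability depends only on the isotopy class of $R$ rel $P\cup S(F)$.

**Lemma 4 (switching exits).** *Let $F$ be a model with $P\cup S(F)\subset\Omega$. Let $R$ be a true frame whose sticks also avoid $F(P)$. Let $\tilde r$ be a lift of $r_c$ starting on $V_c$, and let $K$ be disjoint from $\tilde r$.*

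*Then there are an arbitrarily small perturbation $F'$, which is a model with the same loose critical points and values, and a $P$-equivalence on $K$ such that the discs $\theta(A_d)$ are cores of $F'$. The true sticks of $F'$ have the class $[\tilde r]$ for the index $c$, and the classes $[r_d]$ for $d\ne c$.*

*Proof.* Choose $y\in r_c$ close to $\partial\Delta$. Graft $L_{a_c}$ along the part of $\tilde r$ beyond $y$. Then capture $y$ by a finger from the old end $p_c$. Call the result $F_2$. We have $F_2\circ\psi=F$ off the slit.

Let $A^+$ be $A_c$ together with a thin tongue along $r_c$ containing $y$. By (L), there is an isotopy $\kappa$, supported near $A^+$ and fixing $P\cup F(P)\cup S(F_2)$, that takes $A^+$ into the immediate basin of $a_c$ for $F_2$.

Consider the following path. It goes from $a_c$ through $V_c$ and along $\tilde r$ to the new critical point. It then descends along the lift of $r_c$ in the grafted piece and goes out through the new end. This path is mapped into $A^+$. Its class is $[\tilde r]$, because the grafted piece lies near the endpoint of $\tilde r$.

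The lift of $\kappa$ fixes $P$ and moves this path into the immediate basin. So the new critical point and the new end lie in that basin, and the new end is reached in the class $[\tilde r]$. The other sticks keep their classes.

Let $\eta$ stretch $A_c$ onto $A^+$, by an isotopy supported in a thin neighbourhood of $r_c$. Let $\tilde\eta$ be its lift under $F$. Since $K\cap\tilde r=\emptyset$, the set $\tilde\eta(K)$ misses the slit. So $(\kappa\eta,\ \tilde\kappa\psi\tilde\eta)$ defines a $P$-equivalence on $K$ from $F$ to $F_2$.

Finally, cap the old end so far out that all these compact sets and basin properties persist. The resulting critical point lies in the immediate basin. ∎

We now fix the following setting.

**(H$_j$)** $F$ is a model with $P\cup S(F)\subset X_j$. The iterate $F^j$ is injective on the points of $P$ of level $j$. The frame $R$ is true, and $T$ is adapted at level $j$.

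A *motion* is the final map $g$ of an isotopy that starts at the identity and is supported in $\Delta\setminus T$. It may move the marked points of level $j$.

**Proposition 5.** *Assume (H$_j$). If $g$ is a motion and $g(P)$ avoids the sticks, then $g^{-1}(R)$ is attainable.*

*Proof.* We use induction on $j$.

Let $j=0$. The moving points start outside $\overline\Omega$. We can push their paths off $\overline\Omega$ by an isotopy that preserves the sticks. Then $g$ can be taken to be supported outside $\overline\Omega$, and $g^{-1}(R)$ is itself true.

Now let $j\ge1$.

*Reduction to one crossing.* Up to isotopy, $g$ is a composition of finitely many pushes of single points, each crossing the sticks at most once. Pushes without a crossing do not change the frame.

Suppose the first push has been realised by $F'$ and $\theta$. The disc $\theta(T)$ is isotopic rel $P$ to $T\subset X_{j+1}'$. By (T2), we may assume that $\theta(T)$ is adapted for $F'$. The rest of the motion is then transported to a situation (H$_j$) with fewer crossings.

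So we may assume that $g$ pushes one point $x$ across one stick $r_c$. Let $\Xi$ be the component of $\Delta\setminus(T\cup R)$ containing $x$.

*Descending one level.* Put $P_1=P\cup F(P)$ and $x_1=F(x)$. After an isotopy rel $P$, the sticks avoid $P_1$. Choose $T_1\subset X_j$ adapted at level $j-1$ and containing $F(T)$ and $F(R\cap\Omega)$. Then (H$_{j-1}$) holds for $P_1$ and $T_1$.

The set $F^{-1}(\Delta\setminus T_1)$ avoids $T\cup R$. By (F3), exactly one of its components, $H$, lies in $\Xi$. It is simply connected and contains $P\cap\Xi$. So paths in $\Xi$ with endpoints in $H$ can be homotoped into $H$ rel $P$.

Choose a far lift $\tilde r$ of $r_c$ on the side of $\Xi$, in a small neighbourhood of $p_c$ that misses $K\cup T$. Let $x^*\in H$ be a preimage of $x_1$ still farther out, between $\tilde r$ and $r_c$.

Slide the crossing point along $r_c$ towards $p_c$. The path of $x$ then becomes a path $\sigma\subset H$ from $x$ to $x^*$, followed by a short path across $r_c$ near $p_c$. We may assume that $F(\sigma)$ avoids $P_1\setminus\{x_1\}$.

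Let $h$ be the motion that pushes $x_1$ along $F(\sigma)$, fixing $T_1$ and the rest of $P_1$. Its lift $\tilde h$ pushes $x$ along $\sigma$ and fixes the rest of $P$.

Undoing the short final push takes $r_c$ to an arc of class $[\tilde r]$ with respect to $(P\setminus\{x\})\cup\{x^*\}$. Therefore, with respect to $P$,

$$[g^{-1}(r_c)]=\tilde h^{-1}[\tilde r].\tag{1}$$

*Applying the induction hypothesis.* Let $K_0\subset\Omega$ be a disc containing $K$ and $x^*$. Choose a final subarc of $r_c$ that misses $F(K_0)$. Let $K^+\subset\Omega$ be a compact set containing $K_0$, a path in $V_c$ from $a_c$ to $\tilde r$, and all of $\tilde r$ except the part over that final subarc.

By induction, $h^{-1}(R)$ is attainable with respect to $P_1$. Take a corresponding $F_1$ and $(\theta_1,\tilde\theta_1)$ on $\tilde h^{-1}(K^+)$, and put

$$\Theta=\theta_1h^{-1},\qquad\tilde\Theta=\tilde\theta_1\tilde h^{-1}.$$

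The isotopy defining $h$ fixes $P\subset T_1$. So $(\Theta,\tilde\Theta)$ is a $P$-equivalence on $K^+$, and $\Theta(R)$ is a true frame of $F_1$.

Let $\tilde r_1$ be the $F_1$-lift of $\Theta(r_c)$ that begins as $\tilde\Theta(\tilde r)$. It starts on the component of $F_1^{-1}(\Theta(A_c))$ containing $a_c$. Its final part misses $\tilde\Theta(K_0)$, because the image of that part misses $\Theta(F(K_0))$.

Hence $\tilde r_1$ is disjoint from $\tilde\Theta(K)$. Moreover $P\subset\tilde\Theta(K_0)$, and $\tilde\theta_1$ is isotopic to the identity rel $P$. So $[\tilde r_1]=\tilde h^{-1}[\tilde r]$.

*Switching.* Apply Lemma 4 to $F_1$, $\tilde r_1$ and $\tilde\Theta(K)$, obtaining $F'$ and $\theta_2$. The discs of the frame $\theta_2\Theta(g^{-1}R)$ are cores of $F'$. By (1), its sticks have the classes of the true sticks of $F'$. By (T1), it is isotopic rel $P\cup S(F')$ to a true frame. ∎

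**Proposition 6 (capture).** *Assume (H$_j$). Let $g$ be a motion that takes a subset $Q\subset P$ onto $r_c$ and keeps the other marked points off the sticks. Let $A^+$ be $A_c$ together with a thin tongue along $r_c$ containing $g(Q)$. Put $B=g^{-1}(A^+)$.*

*For every $K$ there are an arbitrarily small perturbation $F'$, capturing only the points $F^j(Q)$, and a $P$-equivalence on $K$ such that*

$$\theta(B)\subset U_c',\qquad\theta(A_d)\subset U_d'\quad\text{for all }d.$$

*The map $F'$ has $n$ ends, one in each $U_d'$. Apart from the old loose ones, its critical points lie in the $U_d'$. Also $S(F')\subset P\cup\bigcup_d\theta(\operatorname{int}A_d)$.*

*Proof.* Let $j=0$. As before, we may assume that $g^{-1}(r_c)$ is a true stick passing through the points of $Q$. Capture them one after another by fingers along it. By (L), an isotopy supported near $B$ and fixing $P\cup A_c$ takes $B$ into $U_c'$. This isotopy and its lift give the equivalence.

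Let $j\ge1$. Apply Proposition 5 to a motion that leaves the points of $Q$ just beside $r_c$, all on the same side. We may then assume that they are joined to $r_c$ by disjoint arcs in one component $\Xi$ of $\Delta\setminus(T\cup R)$, and that $g$ pushes along these arcs.

Choose $P_1$, $T_1$, $H$ and a far lift $\tilde r$ as in the previous proof. Prolong the arcs beside $r_c$ until they reach $\tilde r$, and isotope them into $H$, with their images in general position. Let $h$ push the points of $F(Q)$, one after another, along the images of these arcs. Then $h(F(Q))\subset r_c$, and $\tilde h$ pushes $Q$ along the arcs onto $\tilde r$.

Apply the induction hypothesis to $h$, with a sufficiently large compact set. Let $A_1^+$ be the corresponding disc with tongue, and define $\Theta,\tilde\Theta$ as before. Then $\Theta(A_1^+)\subset U_c'$.

Let $N\subset F^{-1}(A_1^+)$ be a thin disc around an arc that runs from $a_c$ through $V_c$ and along $\tilde r$ past the points of $\tilde h(Q)$. The disc $\tilde\Theta(N)$ contains $a_c$ and is mapped into $U_c'$. So it lies in $U_c'$.

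This disc is isotopic rel $P$ to $\tilde h^{-1}(N)$, hence to $B$, hence to $\Theta(B)$. After an isotopy rel $P$ inside $U_c'$, it contains $\Theta(A_c)$. Therefore $\Theta(B)$ is isotopic rel $P\cup S(F')$ to a disc in $U_c'$. Compose $\Theta$ with this isotopy. ∎

## 5. Joining a preimage to the immediate basin

**Proposition 7.** *Let $F$ be clean of depth $m$, with $n\ge2$. Suppose $F(z)=a_b$ and $z\notin U_b$. Then there is an arbitrarily small perturbation $F'$, clean of depth $m+1$, with $z\in U_b'$.*

*Proof.* Mark the $a_c$ and the loose critical values. Take a true frame and a disc $T$ adapted at level $m$. Let $Y_c$ be the component of $F^{-1}(T)$ containing $a_c$.

Each $Y_c$ is a topological half-plane, and its boundary line covers $\partial T$. All its critical points, and its end, lie in $V_c$. By (F2), the only preimage of $A_c$ in the component of $X_{m+2}$ containing $Y_c$ is $V_c$. In particular $z\notin Y_b$.

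**Step 1: a star of bridges.** We claim that there are disjoint tethers whose bridges all have a foot on $Y_b$.

Take any system of disjoint tethers, and suppose its tree is not a star centred at $Y_b$. Then some neighbour $Y_d$ of $Y_b$ carries another bridge. Choose such a bridge whose foot on the line $\partial Y_d$ is next to the foot of the bridge from $Y_b$.

Slide the foot of its tether along the boundary of a thin neighbourhood of $T$ and the other tethers. The lifted foot travels along $\partial Y_d$, then along the bridge, and arrives on $\partial Y_b$. This increases the valence of $Y_b$, and the claim follows by repetition.

For $c\ne b$, write $\beta_c$ for the bridge from $Y_b$ to $Y_c$, $\tau_c$ for its tether, and $v_c$ for its critical value. Slide all feet into a short arc $I\subset\partial T$ ending on $r_b$.

Starting at the foot of $\beta_c$ on $Y_c$, lift the path that goes along $I$ and $r_b$ to $a_b$. It ends at a preimage $z_c\in Y_c$ of $a_b$. Turning all feet once around $\partial T$ replaces $z_c$ by the next such preimage in $Y_c$. So we can arrange that $z$ is one of the $z_c$.

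**Step 2: clearing the sticks.** Apply Proposition 5 to the motion that pushes each $v_c$ along $\tau_c$ almost to its foot. Let $K$ contain the bridges and the paths that join them to $a_b$, $a_c$ and $z_c$. The new model is clean by (C).

After transporting everything to this model, we may assume that the tethers avoid the sticks. By further isotopies preserving the frame, we may assume that the tethers lie in $X_m$, and that $T$ is so large that $A_c\cup(r_c\cap\Omega)\subset\operatorname{int}Y_c$ for all $c$.

For $c\ne b$, choose disjoint arcs $e_c\subset Y_b\cup\beta_c\cup Y_c$ from $\partial A_b$ to the initial point of $r_c$, otherwise disjoint from the frame. They lie in $X_{m+1}$. So the lift of $A_b\cup e_c$ through $z_c$ stays in one component of $X_{m+2}$, and it ends on $V_c$. Let $\tilde r_c$ be the lift of $r_c$ that continues it.

**Step 3: new critical points.** For each $c\ne b$, choose $w_c\in r_c$ near $\partial\Delta$. Graft a copy of $\overline\Delta$ along the part of $\tilde r_c$ beyond $w_c$.

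Choose points $x_c$ of level $m$, off the sticks and the tethers, such that all the points $F^m(x_c)$ and $F^m(v_c)$ are distinct. Make a finger along $r_c$ to $w_c$. For the $\zeta_k$, use preimages of $x_c$ tending to $p_c$ on the side of $r_c$ from which $e_c$ arrives.

In the resulting model $F_1$ we have $F_1(w_c)=x_c$, so $w_c$ has level $m+1$. Let $P_1$ consist of the points $a_c$, $v_c$, $w_c$ and $x_c$.

Take a path in $X_m$ from $x_c$ to the asymptotic value of $p_c$, and lift it from $\zeta_k$. This shows that $w_c$ is joined to $A_c$ inside $X_{m+1}(F_1)$, close to $r_c$. So $F_1$ has a true frame near the old one, with an adapted disc $T_1$ that consists of $T$ and thin tongues near the $r_c$ containing the $w_c$. The tongues miss the tethers, and the bridges persist.

**Step 4: detours.** Let $Y_c^1$ be the component of $F_1^{-1}(T_1)$ containing $a_c$. It contains no other marked point.

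Start on $\beta_c$ near its foot. Follow $\partial Y_c^1$ on the outside towards the end, on the side chosen in Step 3, and then go to $w_c$. This gives an arc $s_c\subset F_1^{-1}(\Delta\setminus T_1)$. If its initial point is allowed to slide along $e_c$, then $s_c$ is isotopic rel $P_1$ to the arc that runs from the end of $e_c$ along the tongue to $w_c$.

Let $h$ be a motion whose lift $\tilde h$ pushes each $w_c$ back along $s_c$ and just across $\beta_c$. We obtain it by pushing the $x_c$, one after another, along the image paths, in general position and fixing the $v_c$. Then

$$e_c':=\tilde h^{-1}(e_c)\subset F_1^{-1}\bigl(T_1\cup h^{-1}(\tau_c)\bigr).$$

The arc $e_c'$ is isotopic rel $P_1$ to the following arc $e_c^\#$: follow $e_c$, go out along the tongue, go once around $w_c$, and return along the tongue to $A_c$. By an isotopy inside $X_{m+1}(F_1)$, we take the $e_c^\#$ to be disjoint arcs in $T_1$ that avoid $r_b$.

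Let $B$ be a thin disc neighbourhood of

$$A_b\cup(r_b\cap T)\cup I\cup\bigcup_{c\ne b}h^{-1}(\tau_c).$$

Let $T^\#$ be a thin disc neighbourhood of $B\cup\bigcup_{c\ne b}(e_c^\#\cup A_c)$ that omits the $w_c$. Join each $w_c$ to $T^\#$ by a short tether.

We claim that the bridge of this tether joins the components of $F_1^{-1}(T^\#)$ containing $a_b$ and $a_c$.

- The bridge $\tilde h^{-1}(\beta_c)$ connects $a_b$ to $z_c$ inside $F_1^{-1}(B)$.
- The lift of $A_b\cup e_c^\#$ through $z_c$ runs out along $\tilde r_c$, passes the new critical point, and returns in the grafted sheet. It carries one foot of the new bridge.
- The other foot lies on the other local lift of $e_c^\#$. That lift returns along $\tilde r_c$ to $V_c$.

This proves the claim.

**Step 5: capture.** Let $g$ be $h$ followed by the motion that slides each $v_c$ along $\tau_c$, and then beside $I$, onto $r_b$. Up to isotopy, $B$ is the disc of Proposition 6 for $Q=\{v_c\}$.

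Apply that proposition, with $K$ containing the arcs $e_c'$ and all the lifted paths in Step 4. We obtain $F'$ with $\theta(B)\subset U_b'$. The transported old bridges lie in $U_b'$. Hence so do the old loose critical points and all the $z_c$, including $z$.

Thus $F'$ is a model with cores $\theta(B)$ and $\theta(A_c)$, $c\ne b$. Its loose critical values are the $w_c$. They have level $m+1$, and their images under $(F')^{m+1}$ are distinct. By Step 4, the disc $\theta(T^\#)$ has tethers as required in (C). It remains to isotope this disc into $X_{m+2}'$.

We have $T_1\subset X_{m+1}'$ and $\theta(B)\subset X_{m+1}'$, and $\theta$ is isotopic to the identity rel $P_1$. By (T3), an isotopy rel $P_1\cup S(F')$ takes $\theta(T_1\cup B)$ into $X_{m+1}'$. Its lift fixes the $a_c$ and the $w_c$, and it takes $\tilde\theta(e_c')$ into $X_{m+2}'$.

Regarded as arcs from $a_b$ to $a_c$, the four arcs $\tilde\theta(e_c')$, $e_c'$, $e_c^\#$ and $\theta(e_c^\#)$ are isotopic relative to these fixed points. By (T3) again, $\theta(T^\#)$ is isotopic rel $S(F')\cup\{a_1,\dots,a_n\}$ into $X_{m+2}'$. So $F'$ is clean. ∎

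## 6. Enlarging the domain

**Proposition 8.** *Let $F:\Omega\to\Delta$ be clean with $n\ge2$, and let $D\Subset\Delta$ be a round disc centred at $0$. There is a clean model $F':\Omega'\to\Delta'$ with $\Omega'\supset D$ and $\Delta'$ arbitrarily large. It can be taken arbitrarily close to $F$ on any given compact subset of $\Omega$.*

*Proof.* No interpolation is needed here, so the fixed points may move slightly. Let $\rho$ be the radius of $\Delta$ and $m$ the depth. Fix $T$ and tethers as in (C). Enlarge $D$ so that it contains the closure of the original disc, $\overline\Omega$, the tethers, $F^{m+1}(T)$, and the points $F^m(v_i)$.

**Step 1: preparation.** Move each end outside $\overline D$ by a finger that crosses $\partial D$ once. Now $\Omega^*=\Omega\cup D$ is a Jordan domain. The set $D\setminus\overline\Omega$ has $n$ components, which we call lakes. Fix a small $t>0$.

Cap all ends very far out. Join each lake to $\Omega$ by a narrow neck, leaving thin channels along the rest of their common boundary. Transfer the map conformally to the resulting Jordan domain. Call the new map $F_1$, and put $G=\{|F_1|<\rho_0\}$ with $\rho_0<\rho$ very close to $\rho$.

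Apply Lemma 3 to the interiors and to the exteriors, together with Radó's theorem [P, Theorem 2.11]. We obtain:

- $F_1$ is close to $F$ on given compact subsets of $\Omega$;
- $|F_1|$ is close to $\rho$ on given compact subsets of the lakes;
- if $\Phi$ is the exterior Riemann map of $G$, the curve $\{|\Phi|=e^t\}$ is close to $\partial\Omega^*$ as a parametrised curve;
- external rays of $G$ that start near $p_c$ stay near $p_c$ until they reach this curve.

In a far sheet of the $c$-th cap, lift the straight segment from the critical value of the cap to $\rho_0$. Start the lift at a point $\xi_c$ just off the critical point. It ends at a point $z_c\in\partial G$. Continue it along the external ray, and call the whole arc $\Gamma_c$.

Along the lifted segment, $\operatorname{Re}F_1$ has positive derivative. The same holds along the ray at $z_c$, because the ray is normal to $\partial G$. Modify $\Gamma_c$ so that it follows the analytic continuation of the ray just before $z_c$, keeping this property.

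Choose a continuum $C_c\subset F_1^{-1}(\operatorname{int}A_c)$ that contains $a_c$ and neighbourhoods of all critical points over $A_c$, and that meets $\Gamma_c$ only at $\xi_c$. This is possible because $\Gamma_c$ lies in a far sheet.

**Step 2: a polynomial.** By Runge's theorem, choose a polynomial $q$ very close to $F_1$ near $\overline G$. Let $\Phi_N$ be the Faber polynomials of $G$.

Since $\partial G$ is analytic, $\Phi_N-\Phi^N\to0$ exponentially on a neighbourhood of $\mathbb C\setminus G$, and $\Phi_N\to0$ locally uniformly in $G$ [G, Chapter I, §6]. Put $f=q+\Phi_N$. By Dirichlet's approximation theorem, we can take $N$ arbitrarily large with every $\Phi(z_c)^N$ close to $1$.

For large $N$, the function $\operatorname{Re}f$ has positive derivative along each $\Gamma_c$. Indeed, near $z_c$ the real parts of both $q$ and $\Phi^N$ increase. Before that the term $q$ dominates, and afterwards the term $\Phi^N$ dominates.

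The critical points of $f$ lie either near those of $F_1$ in $G$, or near $\partial G$. At the latter, $N\Phi^{N-1}\Phi'=-q'+o(1)$. This gives $\Phi^N=O(1/N)$, so the critical value has modulus close to $\rho$.

Call these the *outer* critical values. They lie outside $\overline{\Omega^*}$. After a tiny change of $f$, all critical points are simple and have distinct values.

**Step 3: restoring the ends.** Let $\Delta'$ have radius $e^{tN}$. Then $f^{-1}(\Delta')$ is a Jordan domain whose boundary is close to $\{|\Phi|=e^t\}$.

Cut this domain along each $\Gamma_c$, on which $f$ is injective. Cut the surface $L_{f(\xi_c)}$ over $\Delta'$ along a lift of $f(\Gamma_c)$, and glue its two halves to the two sides of $\Gamma_c$. The result is a surface over $\Delta'$ with $n$ ends. Uniformise it on $\Omega^*$ to obtain $F'$.

As $t\to0$ and the other approximations improve, the slits shrink to the points $p_c$. By Radó's theorem and Lemma 3, $F'=f\circ\psi^{-1}$ with $\psi$ close to the identity on compact sets. Thus $F'$ is close to $F$ on compact subsets of $\Omega$, and $|F'|$ is close to $\rho$ on compact subsets of the lakes.

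It follows that $F'$ is a model:

- the continua $C_c$ put the ends, and all critical points over the cores, in the immediate basins;
- the $n-1$ old loose critical values now have level $m+1$;
- the outer critical values have level $0$.

Moreover $T\subset X_{m+2}'$. The old bridges persist, so the $a_c$ lie in different components of $(F')^{-1}(T)$.

**Step 4: absorbing the outer values.** We capture the outer values one at a time. We keep the following property: some disc $T\subset X_{m+2}'$ contains the cores, and $(F')^{-1}(T)$ separates the $a_c$.

Let $T^*$ be a disc neighbourhood of the closure of the current domain that contains no remaining outer value. By enlarging $T$ and choosing the true sticks suitably, we may assume that they meet $T$ and $T^*$ in initial subarcs.

Because of the old bridges, all the $a_c$ and all the ends lie in one component $M$ of $(F')^{-1}(T^*)$. The graph of bridges for $T^*$ is connected. So some outer value $y$ has a tether to $T^*$ whose bridge has a foot on $M$.

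Every boundary curve of $M$ tends to ends. So we can slide the foot of the tether along $\partial T^*$ until the lifted foot lies on a far lift of some stick $r_c$. Use $r_c\cap T^*$, followed by this tether, as the beginning of a true stick, and capture $y$ by (L).

The critical point over $y$ is joined to $V_c$ by a lift of this arc, so it enters the immediate basin. Add the captured arc to $T$. The only new connection in $(F')^{-1}(T)$ leads to a component outside $M$. So the $a_c$ remain separated.

When all outer values have been captured, only the $n-1$ old loose critical values remain. If necessary, precompose with a polynomial close to the identity to make their $(m+1)$-st iterates distinct. The model is now clean of depth $m+1$. ∎

## 7. Adding a basin

Suppose an end $p$ has asymptotic value $\alpha\notin\overline\Omega$. Make a finger from $p$ that ends in a fixed round disc about $y=\alpha$, with $F(\zeta_k)\to\alpha$.

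The new maps omit $\alpha$ on this disc, so by Hurwitz's theorem they converge to $\alpha$ there. We obtain an attracting fixed point near $\alpha$. Its immediate basin contains a fixed disc $B$ about $\alpha$, and it contains the end. We call this *planting a basin*.

Applied to $L_\alpha$, uniformised on a small disc, this gives a clean model with $n=1$ and depth $0$.

**Proposition 9.** *A clean model with $n\ge1$ basins has arbitrarily small perturbations that are clean, of the same depth $m$, with $n+1$ basins.*

*Proof.* Take a true frame, an adapted disc $T$, and tethers as in (C). As in Step 2 of Proposition 7, we may assume that the tethers avoid the sticks. Let $N$ be a thin neighbourhood of $A_1\cup r_1$ that misses the tethers and the rest of the frame.

Choose $\alpha\in N\setminus(\overline\Omega\cup r_1)$ beside $r_1$, and a far lift $\tilde r\subset N$ of $r_1$ on the same side. Choose $y\in r_1$ near $\partial\Delta$, and let $\ell$ be the part of $r_1$ from $y$ to $\partial\Delta$. Perform three surgeries.

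1. Graft $L_\alpha$ along the lift of $\ell$ in $\tilde r$.
2. Plant a basin at $\alpha$, using a finger in $N\setminus r_1$.
3. If $m\ge1$, make a finger along $r_1$ to $y$, where $F(\zeta_k)$ is a fixed generic point of level $m-1$.

Now $y$ has level $m$. As in Step 3 of Proposition 7, there is a path $\delta\subset X_m$, close to $r_1$, from the initial point $o$ of $r_1$ to $y$.

We claim that for each $i\le m+1$ there is a path $\gamma_i\subset X_i\cap(N\setminus\ell)$ from $o$ to $\alpha$. This is clear for $i=0$. Given $\gamma_i$ with $i\le m$, define $\gamma_{i+1}$ as follows.

- Go inside $U_1\cap N$ from $o$ to the start of $\tilde r$.
- Follow the lift of $\delta$ to the new critical point, and return along the other lift of $\delta$.
- Follow the lift of $\gamma_i$ until it enters the preimage of $B$. This lift stays in the grafted piece, because $\gamma_i$ avoids $\ell$.
- Continue to $\alpha$ inside that preimage, which lies in the new basin.

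This path lies in $X_{i+1}\cap N$. It avoids $\ell$, because the last finger comes from a neighbourhood of $p_1$ that is much farther out than $\tilde r$ and the grafted piece. This proves the claim.

Let $T'$ be a thin neighbourhood of the union of $T$, $B$ and an arc joining them beside $r_1$. By the claim, $T'$ is isotopic, rel the singular values and the fixed points, to a disc in $X_{m+1}$.

Tether $y$ to $T'$ along $r_1$. Its bridge joins the component containing $a_1$ to the component containing the new end, and hence $a_{n+1}$. The old bridges persist, so (C) holds. ∎

## 8. Proof of Theorem 1

**Lemma 10.** *Let $F$ be clean and let $O\subset\Omega$ be an open disc. There is an arbitrarily small clean perturbation for which some point of $O$ is attracted to one of the $a_c$.*

*Proof.* Suppose no point of $O$ is attracted to any $a_c$ under $F$. Let $C$ be the union of the orbits of the loose critical values and of closed hyperbolic discs in the $U_c$, centred at $a_c$ and containing the cores. Then $F(C\cap\Omega)\subset C$, and $F$ is a covering over $\Delta\setminus C$.

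Assume that all orbits starting in $O$ stay in $\Omega$. They then avoid a neighbourhood of $C$. Since $\Omega\Subset\Delta$, the map $F$ uniformly expands the hyperbolic metric of $\Delta\setminus C$ along these orbits. This contradicts Cauchy's estimate for the bounded iterates on $O$.

So some open subset of $O$ consists of points that have a level. Choose one whose orbit avoids the loose critical orbits, and capture the last point of its orbit by (L). Condition (C) persists. ∎

Using Section 7, start with a clean model $F_0$ over a disc of radius greater than $2$. Give it $n$ basins if $n$ is finite, and two basins if $n=\infty$. Whenever a basin is created, fix a closed round disc $B_c$ about $a_c$ that is mapped into its own interior.

Let $D_k=\{|z|\le k\}$. Let $O_k\subset D_k$ be a sequence of open discs that contains a base for the topology of $\mathbb C$.

We construct clean models $F_k:\Omega_k\to\Delta_k$ with $D_k\subset\Omega_k$ and $D_{k+2}\subset\Delta_k$, such that:

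**(a$_k$)** for every basin created so far, $F_k(B_c)\subset\operatorname{int}B_c$ and $D_k\cap F_k^{-1}(B_c)\subset U_c(F_k)$;

**(b$_k$)** some point of $O_k$ is attracted to one of the fixed points.

Suppose $F_{k-1}$ is given. If $n=\infty$, first add a basin by Proposition 9. Then enlarge the domain by Proposition 8, and call the result $F$.

The compact set $D_k\cap F^{-1}(B_c)$ meets only finitely many components of $F^{-1}(U_c)$. Each of these, other than $U_c$, contains no critical point or end. It is therefore mapped conformally onto $U_c$ and contains a preimage of $a_c$.

In each such component, choose a compact connected set containing this preimage and a neighbourhood of the part of $D_k\cap F^{-1}(B_c)$ that lies in the component. These sets remain in the basin of $a_c$ under small perturbations. So finitely many applications of Proposition 7 give (a$_k$). Lemma 10 then gives (b$_k$).

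Properties (a$_k$) and (b$_k$) hold for every holomorphic function that is within some $\varepsilon_k>0$ of $F_k$ on a sufficiently large compact set $K_k\subset\Omega_k$. Take $K_k\supset K_{k-1}\cup D_k$. Make all later changes so small that their sum on $K_k$ is less than $\min(\varepsilon_k,2^{-k})$. Then $F_k$ converges locally uniformly to an entire function $f$ that satisfies every (a$_k$) and (b$_k$).

Let $U_c$ now denote the Fatou component of $f$ containing $B_c$. These are the immediate basins of distinct attracting fixed points. By (a$_k$), we have $f^{-1}(B_c)\subset U_c$.

By Iversen's theorem, every component $V$ of $f^{-1}(U_c)$ has dense image in $U_c$. So $V$ meets $f^{-1}(B_c)$, and therefore $V=U_c$. Thus every $U_c$ is completely invariant.

By (b$_k$), the union of the $U_c$ is dense in $\mathbb C$. So there are no other Fatou components.

Finally, $f$ is transcendental. A polynomial of degree at least two has a non-empty open basin of infinity, and a polynomial of lower degree cannot have two attracting fixed points. ∎
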